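# Asymptotic independence fails for shortest-of-*d* FIFO queues: a counterexample to the Bramson–Lu–Prabhakar ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the supermarket model, each job joins the shortest of $d$ queues sampled from $N$. The Bramson–Lu–Prabhakar ansatz asserts that, for every service distribution and every fixed load below one, the stationary queues become independent as $N\to\infty$. We disprove it for FIFO service. For every sufficiently large fixed $d$, there is an open set of service distributions and loads for which two stationary queue lengths remain correlated as $N\to\infty$. This set contains phase-type laws and laws with smooth densities. The cause is a spontaneous partial synchronization of the service completions.

## 1. Introduction

There are $N$ unit-speed FIFO servers. Jobs arrive as a Poisson process of rate $\nu N$ and have i.i.d. sizes with law $G$. Each job samples $d$ queues uniformly and joins one with the fewest jobs, breaking ties uniformly. Sampling may be with or without replacement. If the load $\nu\int x\,G(dx)$ is below one, there is a unique stationary law [FC, B].

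Bramson, Lu and Prabhakar [BLP1, BLP2] proposed the following. The FIFO version is stated in [BLP3, §2].

> **Ansatz.** For every $d\ge2$, every $G$ and every load below one, the stationary law of any fixed number of queues converges, as $N\to\infty$, to a product law. Its marginal is the unique equilibrium of the associated cavity process.

**Previous results.** Asymptotic independence is known in these cases:

- exponential service [VDK, M, Gr, LM];
- FIFO service with decreasing hazard rate, at every load below one [BLP2];
- general service at sufficiently small load [BLP2].

Van Houdt [VH] proved global attraction of the mean-field fixed point for a class of Coxian laws containing the hyperexponential ones. These laws also have decreasing hazard rate.

For general $G$, Aghajani and Ramanan [AgR] proved the finite-horizon hydrodynamic limit. Agarwal and Ramanan [AR] characterized its invariant states and gave numerical support for convergence of the stationary laws, which they left open. The tail asymptotics of [BLP3] are conditional on the ansatz. Convergence of the mean-field equations to a fixed point for general phase-type service is asserted in [LL, Theorem 7]. Our theorem rules out global attraction in that generality.

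**The new result.** Let $\mathcal W_1$ be the Wasserstein distance, and put
$$K=10^{60},\qquad p=1/K,\qquad \sigma=1-p,\qquad G_0=\sigma\delta_0+p\delta_1 .$$

**Theorem 1.** *There are $q\in[\frac12,\frac34]$ and $d_0$ such that for every $d\ge d_0$ there is $\delta>0$ with the following property. If $G$ is a law on $(0,\infty)$ and*
$$\mathcal W_1(G,G_0)\le\delta,\qquad |\nu-Kq^{1/d}|\le\delta,\qquad N\ge1/\delta,$$
*then the load is below one, and the stationary queue lengths satisfy*
$$\sup_k\ \operatorname{Cov}\big(\mathbf 1_{\{Q_1\ge k\}},\mathbf 1_{\{Q_2\ge k\}}\big)\ge\delta .$$

Here $d$, $G$ and $\nu$ stay fixed as $N\to\infty$, and a change of time unit gives $G$ mean one. So the ansatz is false. The stationary empirical queue-length distribution has no deterministic limit along any subsequence.

The constants are enormous and not optimized. We do not decide the case $d=2$ or other service disciplines, and we do not identify the stationary limit.

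**Method.** Kalimulina [Ka] found a random stationary limit for exponential service requirements at the critical load $1-1/N$. Her key idea is that, near saturation, a quantity conserved in the absence of idling becomes a slow coordinate that determines the whole profile. Its drift is found by resolving the very small idle fraction through level-by-level balance and correctors.

We apply this idea to a different conserved quantity, at a load that does not depend on $N$. No theorem of [Ka] is needed. Under $G_0$, a server's completion times modulo one, its *phase*, change only when it idles. The idle fraction is of order $1/d$, so the distribution of phases is slow.

Heuristically, most queues have length $K$ or $K+1$. Just before a bunch of servers complete service, queues of length $K$ are scarce, so each receives jobs faster. A server at the front of the bunch misses this moment, because it has just dropped below $K$. It is therefore more likely to idle at its next completion, which delays it into the bunch.

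Sections 2–4 make this precise: the phase density obeys the Burgers–Sivashinsky equation [Go] in its unstable regime. Section 5 shows that the resulting oscillation persists. Sections 6–7 show that starting it is much cheaper than stopping it, in the spirit of [FW]. Synchronization was previously found in closed multiclass mean-field networks in [RSV].

## 2. The limit equation and the constants

Let $\mathbb T=\mathbb R/\mathbb Z$. For a mean-zero function $v$ on $\mathbb T$, let $v^{(1)}$ be its projection on the span of $\cos2\pi x$ and $\sin2\pi x$. Put $X=\|v^{(1)}\|_2$ and $Z=\|v-v^{(1)}\|_2$.

**Lemma 2.** *There is $\Gamma\in(4\pi^2,5\pi^2]$ such that the following holds with $g=\Gamma-4\pi^2$. Let $\alpha\in[0,1]$ and $\gamma\in\mathbb R$. Let $v$ be a continuous distributional solution of*
$$v_\tau=v_{xx}+\Gamma v+\gamma v_x-\alpha vv_x\quad\text{on }(-\infty,0]\times\mathbb T,$$
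*with zero spatial mean and $|v|\le4$. Then*
$$Z\le X,\qquad (X^2)'\ge2(g-9\alpha X)X^2. \tag{1}$$
*If $\alpha=1$, then $|v|<1$ everywhere.*

*Proof.* A moving frame removes $\gamma$. By standard parabolic regularity, $v$ is smooth, with derivative bounds uniform in $\alpha\in[0,1]$ and $\Gamma\in[4\pi^2,5\pi^2]$. Put $\mathcal N=\frac\alpha2\int v^2v^{(1)}_x$. Since $\int v^2v_x=0$,
$$\tfrac12(X^2)'=gX^2+\mathcal N,\qquad \tfrac12(Z^2)'\le-11\pi^2Z^2-\mathcal N .$$

We have $|\mathcal N|\le4\pi\|v\|_2X$. Whenever $Z>X$, it follows that
$$\tfrac12(Z^2-X^2)'\le(8\sqrt2\pi-11\pi^2)Z^2\le-(Z^2-X^2).$$
A positive value of $Z^2-X^2$ would therefore grow without bound backward in time. Hence $Z\le X$. Now $|\mathcal N|\le\frac\alpha2\|v\|_2^2\|v^{(1)}_x\|_\infty\le9\alpha X^3$, which proves (1).

Suppose the last assertion fails along a sequence $\Gamma\downarrow4\pi^2$. Time shifts and compactness give a solution with $\Gamma=4\pi^2$, $\alpha=1$ and $v(0,\cdot)\ne0$. It satisfies $(\|v\|_2^2)'\le-22\pi^2Z^2$. So a subsequence of its shifts toward $\tau=-\infty$ converges to a nonzero solution with $Z\equiv0$. For that solution, $vv_x$ is a nonzero second harmonic, while every other term is a first harmonic. This is a contradiction. ∎

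For $\mu>0$, define
$$y=e^{-\mu},\quad n=\frac{1-y}{\mu},\quad z_0=\sigma+py,\quad P=\sigma^{K-1}z_0,\quad q=1-P,$$
$$V=\frac Pq,\qquad D=\frac{P(1+q)}{2q^2},\qquad \ell=\log\frac q{p(1-y)} .$$
Then $n>y$ and $\frac14\le\sigma^K<P<\sigma^{K-1}\le\frac12$. **Fix $\mu$** so that
$$\Gamma=\frac{\sigma^{K-1}y\mu(V+\ell)}{qDn}=\frac{2(P+q\ell)}{(1+q)z_0}\cdot\frac{\mu^2}{e^\mu-1}. \tag{2}$$
This is possible by continuity. The right side tends to $0$ as $\mu\downarrow0$, and at $\mu=1$ it is at least $\frac{2\log(K/2)}{3(e-1)}>5\pi^2$.

Finally, set
$$\varepsilon=1/d,\qquad\lambda=q^{1/d},\qquad \nu_d=\lambda/p,\qquad L=1+\varepsilon V,\qquad\bar\rho=\varepsilon D/V^2.$$
In Sections 3–5, constants do not depend on $d$.

## 3. The cavity queue

An *environment* is a bounded measurable family of rates $a_k(t)\ge0$, $k\ge0$. The *cavity queue* is a single FIFO queue with job-size law $G_0$. It receives arrivals at rate $a_k(t)$ when its length is $k$. Jobs of size zero leave immediately on reaching the server. Write $u_k(t)=\mathbb P(Q(t)\ge k)$.

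The mean-field rates are
$$A_k(u)=\nu_d\sum_{j=0}^{d-1}u_k^ju_{k+1}^{d-1-j}.$$
With $h_k=\lambda u_k^d$, they satisfy $pA_k(u)(u_k-u_{k+1})=h_k-h_{k+1}$.

We use the following flows:

- $s_k(t)$ is the intensity of starts of unit jobs with $k$ jobs present.
- $r_j(t)$ is the intensity of completions of unit jobs with $j$ jobs present just before.
- $w=pa_0(1-u_1)$ is the intensity of starts from the idle state.

Write $\mathbf s,\mathbf r$ for the row vectors, $r=\sum_jr_j$, and $r_{>k}=\sum_{j>k}r_j$, with similar notation for other partial sums. Let $\Pi(t',t)$ be the transition matrix of the pure birth process with rates $a$. Revealing job sizes only at the server gives
$$\mathbf r(t)=\mathbf s(t-1)\Pi(t-1,t),\qquad s_k=\sum_{j>k}p\sigma^{j-k-1}r_j+\mathbf 1_{\{k=1\}}w, \tag{3}$$
$$u_k(t)=\int_{t-1}^t\big(\mathbf s(t')\Pi(t',t)\big)_{\ge k}\,dt'\qquad(k\ge1). \tag{4}$$
With $\phi_k=\sum_{j\ge k}\sigma^{j-k}r_j$, level crossing gives
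$$u_1'=w-\phi_1,\qquad u_k'=a_{k-1}(u_{k-1}-u_k)-\phi_k\quad(k\ge2). \tag{5}$$
Summing these relations yields
$$r(t+1)=r(t)+u_1'(t),\qquad u_1(t)=\int_t^{t+1}r, \tag{6}$$
$$\Big(u_1+p\sum_{k=2}^mu_k\Big)'=p\sum_{k<m}a_k(u_k-u_{k+1})-\sum_j\sigma^{(j-m)_+}r_j. \tag{7}$$

An *equilibrium* is a tail sequence $u^*$, with $u_k^*\to0$, that is the stationary tail of the cavity queue in the constant environment $a^*=A(u^*)$. Stars denote equilibrium values. We will not need existence or uniqueness of equilibria.

**Lemma 3.** *Every equilibrium satisfies $u_1^*=r^*=\lambda$, $\phi_1^*=\lambda P$, and $s^*_{>k}=h^*_{k+1}$ for $k\ge1$. Along any sequence of equilibria with $d\to\infty$,*
$$h_k^*\to h_k^\infty:=1-z_0\sigma^{K-k}\quad(1\le k\le K),\qquad a_K^*\to\mu,\qquad u_{K+1}^*\to1-n .$$
*Moreover, for some $c>0$ and all large $d$, we have $h_k^*\le e^{-cd(k-K)}$ for $k>K$, and $\sum_{j\ne K,K+1}r_j^*\le e^{-cd}$.*

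*Proof.* Omit the stars. By (7), $\lambda-h_k=\sum_j\sigma^{(j-k)_+}r_j$. Letting $k\to\infty$ gives $r=\lambda$. Hence $u_1=\lambda$, $h_1=\lambda q$ and $\phi_1=\lambda P$. Also $h_k=\sum_{j>k}(1-\sigma^{j-k})r_j$. Together with (3) and (4), this gives
$$s_{>k}=h_{k+1},\qquad u_{k+1}\le r_{>k}\le h_k/p. \tag{8}$$

Pass to a subsequence on which every $h_k$ and $r_j$ converges. For $j<k$ we have $a_j\ge dh_k$. So if $\lim h_k>0$, then $r_{<k}$ is exponentially small in $d$. This cannot hold for all $k$, because $\phi_1\to P$.

Let $K'\ge1$ be the last index with $\lim h_{K'}>0$. By (8), $r_{>K'+1}\to0$. Therefore $P=\sigma^{K'-1}(\sigma+p\lim r_{K'})$. This forces $K'=K$ and $r_K\to y$, which gives the limits of the $h_k$.

Next, $s_{>K}\to0$, and the time to climb to level $K$ tends to zero in probability. Thus $r_K=e^{-a_K}+o(1)$, so $a_K\to\mu$. It follows that $u_K-u_{K+1}=(h_K-h_{K+1})/(pa_K)\to n$, while $u_K\to1$. Finally, (8) gives $h_{k+1}\le u_{K+1}^{d-1}h_k/p$ for $k\ge K$. This yields the remaining bounds. ∎

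## 4. The slow dynamics of the phases

Fix a Lipschitz function $\chi:\mathbb R\to[0,1]$ that is positive exactly on an interval $(0,\tau_1)$. For $0<\rho_0\le\varepsilon^2$, define the forcing
$$f(t)=\rho_0\,\chi(D\varepsilon^2t)\cos(2\pi t/L).$$
Consider a cavity queue that is in an equilibrium, with $a=a^*$, up to time $0$. Measure its deviation by the continuous functions
$$\Delta(t)=\max\Big\{\max_{k\le K}|h_k(t)-h_k^*|,\ p\sup_{k>K}|u_k(t)-u_k^*|\Big\},\qquad M(t)=\max\Big\{\rho_0,\sup_{t'\le t}\Delta(t')\Big\}.$$
Call it a *pseudo-orbit up to time $T$* if
$$|a_k(t)-A_k(u(t))-\mathbf 1_{\{k=0\}}f(t)|\le\varepsilon^2M(t)\qquad(k\ge0,\ t\le T). \tag{9}$$

**Proposition 4.** *There are constants $\gamma\in\mathbb R$ and $c_0,C>0$, independent of $\chi$, with the following property. Take $d\to\infty$ and pseudo-orbits up to times $t_d\ge0$ such that $\rho:=M(t_d)\le\bar\rho$. Put*
$$\tau(t)=D\varepsilon^2(t-t_d),\qquad \Psi(t)=(\tau(t),\ t/L\bmod1).$$
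*Along a subsequence, $\rho/\bar\rho\to\alpha$, $\rho_0/\rho\to\varphi$ and $\tau(0)\to\tau_0\in[-\infty,0]$, and there is a continuous $v$ on $(-\infty,0]\times\mathbb T$ such that:*

1. *$v$ has zero spatial mean, vanishes for $\tau\le\tau_0$, and satisfies $|v|\le4$ and $|v(\tau,x)-v(\tau,x')|\le C|x-x'|^{1/2}$.*
2. *In distributions, with the last term absent if $\tau_0=-\infty$,*
$$v_\tau=v_{xx}+\Gamma v+\gamma v_x-\alpha vv_x-c_0\varphi\,\chi(\tau-\tau_0)\sin2\pi x. \tag{10}$$
3. *Uniformly for $t\le t_d$ with $\tau(t)$ bounded,*
$$\frac{h_1(t)-h_1^*}\rho=-Pv(\Psi(t))+o(1),\qquad\frac{\Delta(t)}\rho\le\|v(\tau(t),\cdot)\|_\infty+o(1). \tag{11}$$

*Proof.* All $O(\cdot)$ and $o(\cdot)$ terms are uniform on $(-\infty,t_d]$. Note that $\rho=O(\varepsilon)$. For any quantity $x$, write
$$\hat x=\frac{x-x^*}\rho,\qquad\overline x(t)=\int_{t-1}^tx,\qquad Sx(t)=x(t-1).$$
Call a uniformly bounded sequence of functions *tame* if $x(t)-x(t')\to0$ whenever $d\to\infty$ and $t-t'\to0$.

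We will use an elementary relaxation fact. Suppose $x$ is bounded and $x'=c(t)(x^\circ-x)$, with $c(t)\ge c_d>0$. Then $x(t)$ is an average of past values of $x^\circ$, with weight at most $e^{-c_ds}$ before time $t-s$. Hence:

- if $x^\circ=o(1)$, then $x=o(1)$;
- if $x^\circ$ is tame and $c_d\to\infty$, then $x=x^\circ+o(1)$.

### Step 1. Only completions at levels $K$ and $K+1$ matter

For $k\le K$, we have $u_k=(h_k/\lambda)^\varepsilon$, so $\hat u_k=O(\varepsilon)$. For $1\le k<K$, regard $\varepsilon A_k$ as a function of $(h_k,h_{k+1})$. Near $(h_k^\infty,h_{k+1}^\infty)$ it converges in $C^2$ to
$$\frac{h_k-h_{k+1}}{p\log(h_k/h_{k+1})}. \tag{12}$$
Thus $\varepsilon a_k$ has a positive limit, and $\varepsilon\hat a_k$ is a fixed linear combination of $\hat h_k$ and $\hat h_{k+1}$, up to $o(1)$.

Since $u_{K+1}$ is bounded away from one, $a_k$, $\hat a_k$ and $\hat h_k$ are $O(\varepsilon^2)$, uniformly in $k>K$. With $\psi=p\hat u_{K+1}$,
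$$\hat a_K=\frac{\hat h_K+\mu\psi}{pn}+o(1). \tag{13}$$
Also,
$$\hat w=-\hat h_1+\varepsilon p\log(1/q)\,f/\rho+O(\varepsilon^2). \tag{14}$$

Put $\omega_j=2^{(j-K-1)_+}$, $\|\mathbf x\|=\sum_j\omega_j|x_j|$ and $\|\mathbf x\|_+=\sum_{j>K+1}\omega_j|x_j|$. Over time spans of length at most one, the rate bounds give:

- $\|\Pi_{k\cdot}\|\le(1+O(\varepsilon^2))\omega_k$ for all $k$;
- $\|\Pi_{k\cdot}\|_+=O(\varepsilon^2)$ for $k\le K+1$;
- $\Pi_{kj}(t',t)\le Ce^{-cd(t-t')}$ for $j<K$.

The same bounds hold for $\Pi^*$. Insert them in Duhamel's formula
$$\hat\Pi_{k\cdot}(t',t)=\sum_j\int_{t'}^t\Pi^*_{kj}(t',s)\,\hat a_j(s)\,\big[\Pi_{j+1,\cdot}-\Pi_{j\cdot}\big](s,t)\,ds .$$
For $j<K$, the factor $\hat a_j=O(d)$ is offset by $\int\Pi^*_{kj}=O(\varepsilon)$. We obtain
$$\|\hat\Pi_{k\cdot}\|=O(\omega_k),\qquad\|\hat\Pi_{k\cdot}\|_+=O(\varepsilon^2\omega_k),\qquad\hat\Pi_{kj}(t-1,t)=O(\varepsilon^2)\quad(j<K).$$

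By (3),
$$\hat{\mathbf r}=(S\hat{\mathbf s})\Pi+\mathbf s^*\hat\Pi,\qquad\|\hat{\mathbf s}\|\le\tfrac34\|\hat{\mathbf r}\|+|\hat w|,\qquad\sum_{k>K}\omega_k|\hat s_k|\le\tfrac12\|\hat{\mathbf r}\|_+ .$$
Indeed, a completion at a level $j\le K+1$ empties the queue with probability at least $\frac14$. A completion at a higher level at least halves the weight.

By Lemma 3, $\|\mathbf s^*\|=O(1)$. The suprema over $t\le t_d$ of the norms above are finite, because hatted quantities vanish for $t\le0$. Taking suprema gives first $\|\hat{\mathbf r}\|+\|\hat{\mathbf s}\|=O(1)$, and then $\|\hat{\mathbf r}\|_+=O(\varepsilon^2)$. Using (4) as well, we get
$$\sum_{j\ne K,K+1}|\hat r_j|+\sum_{k>K}|\hat s_k|+\sup_{k>K+1}|\hat u_k|=O(\varepsilon^2). \tag{15}$$
In particular, with $z=\sigma r+pr_{\le K}$,
$$\hat\phi_k=\sigma^{K-k}\hat z+O(\varepsilon^2)\quad(k\le K),\qquad p\hat\phi_{K+1}=\hat r-\hat z+O(\varepsilon^2). \tag{16}$$

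### Step 2. The idle fraction to second order

Start the birth process at level $k<K$ at time $t-1$, and let $T_K$ be its hitting time of $K$. For this definition, use the rates $a^*$ after time $t$. Put
$$\Theta_k=\int_{t-1}^{T_K\wedge t}a_K,\qquad b_k(t)=d\,\mathbb E[e^{\Theta_k}-1],\qquad b=\sum_{k<K}(Ss_k)\,b_k .$$
The probability of not passing level $K$ by time $t$ is $\mathbb E\exp(-\int_{T_K\wedge t}^ta_K)$. So, with $J=\overline{\hat a_K}$ and $y_*=e^{-a_K^*}$, we have exactly
$$r_{\le K}=y_*e^{-\rho J}\,(r+\varepsilon b-Ss_{>K}). \tag{17}$$

Construct the birth process from independent unit exponentials $E_j$. Its holding time at $j$ is $E_j/\langle a_j\rangle_j$, where $\langle\cdot\rangle_j$ denotes the average over that holding interval. Use the same exponentials in equilibrium, and let $\Sigma=\sum_{j=k}^{K-1}E_j$. By Step 1,
$$0\le\Theta_k\le C\min(1,\varepsilon\Sigma),\qquad|\Theta_k-\Theta_k^*|\le C\varepsilon\rho\Sigma. \tag{18}$$
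Hence $b$ and $\hat b$ are $O(1)$.

Put $P_1=p\sigma^{K-1}y_*$. In equilibrium, (17) and $\phi_1^*=\lambda P$ give
$$\sigma^{K-1}(\sigma+py_*)=P-\varepsilon P_1b^*+O(\varepsilon^2).$$
Expanding (17), with $r=1+O(\varepsilon)$, now yields
$$\hat\phi_1=P\hat r-P_1J+\varepsilon P_1(\hat b-b^*\hat r)+O(\varepsilon|J|+\varepsilon^2). \tag{19}$$

Let $I=-\hat u_1/\varepsilon$, which is $O(1)$. Since $h_1=\lambda q(1-\varepsilon\rho I/\lambda)^d$,
$$\hat h_1=-qI+\tfrac12q\rho I^2+O(\varepsilon^2).$$
Substituting this, (14) and (19) in (5) gives
$$\varepsilon I'+qI=P\hat r-P_1J+\varepsilon H, \tag{20}$$
where
$$H=P_1(\hat b-b^*\hat r)+\frac{q\rho}{2\varepsilon}I^2-p\log(1/q)\frac f\rho+O(|J|+\varepsilon)=O(1). \tag{21}$$

### Step 3. A corrector, and compactness

Let $E$ be a unit exponential. Define the averaging operators
$$\kappa x(t)=\mathbb E\,x(t-\varepsilon E/q),\qquad R=S(q+P\kappa).$$
Then $Rx(t)=\mathbb E\,x(t-\zeta)$, where $\zeta$ has mean $L$ and variance $2D\varepsilon^2$. Also $(1-\kappa)x=(\varepsilon/q)(\kappa x)'$.

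By (20), $\varepsilon I'=(1-\kappa)(P\hat r-P_1J+\varepsilon H)$. By (6), $\hat r=S(\hat r-\varepsilon I')$. Therefore
$$(1-R)\hat r=P_1S(1-\kappa)J-\varepsilon S(1-\kappa)H .$$
Now use the two identities
$$(1-\kappa)J=\frac\varepsilon q\,\kappa(1-S)\hat a_K,\qquad1-S=(1-R)-PS(1-\kappa).$$
For the corrected variable $\tilde r=\hat r-\varepsilon(P_1/q)S\kappa\hat a_K$, they give
$$(1-R)\tilde r=-\varepsilon S(1-\kappa)F,\qquad F=H+VP_1S\kappa\hat a_K=O(1). \tag{22}$$

Expand $(q+P\kappa)^m$ binomially. The binomial weights are unimodal, with maximum $O((m+1)^{-1/2})$. So $(1-\kappa)R^m$ has norm $O((m+1)^{-1/2})$ on bounded functions. For $m\ge1$, it follows that
$$\tilde r-R^m\tilde r=O(\varepsilon\sqrt m),\qquad(1-\kappa)R^m\tilde r=O(m^{-1/2}),\qquad(\kappa R^m\tilde r)'=O(\varepsilon^{-1}m^{-1/2}). \tag{23}$$
Taking $m=\lceil(|t-t'|+\varepsilon)/\varepsilon^2\rceil$ gives
$$|\hat r(t)-\hat r(t')|\le C(|t-t'|+\varepsilon)^{1/2}. \tag{24}$$
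The operator $R^m$ averages over a delay with mean $mL$ and standard deviation $O(\varepsilon\sqrt m)$. Hence (23), (24) and boundedness give
$$|\hat r(t)-\hat r(t-mL)|\le C(\varepsilon^2m)^{1/4}. \tag{25}$$
In particular, $\hat r$ is tame and $S\hat r=\hat r+o(1)$.

The curves $\Psi$ become dense in $(-\infty,0]\times\mathbb T$. By (24) and (25), $\hat r$ is asymptotically equicontinuous as a function of $\Psi(t)$. The Arzelà–Ascoli argument gives a subsequence and a continuous $v$ such that $\hat r(t)-v(\Psi(t))\to0$, uniformly for bounded $\tau(t)$. This $v$ has the stated Hölder bound and vanishes for $\tau\le\tau_0$. It has zero mean because, by (6),
$$\overline{\hat r}=-\varepsilon SI. \tag{26}$$

### Step 4. The remaining variables are determined by $\hat r$

The function $J$ is uniformly Lipschitz. By (16) and (19), $\hat z=z_0\hat r-pyJ+o(1)$, so $\hat z$ is tame. The relaxation fact applied to (20) gives $\hat h_1=-\sigma^{K-1}\hat z+o(1)$. For $2\le k\le K$, (5) reads
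$$\hat h_k'=\frac{d\,h_k}{p\,u_k}\Big(\hat h_{k-1}-p\sigma^{K-k}\hat z+o(1)-\hat h_k\Big).$$
Induction therefore gives $\hat h_k=-\sigma^{K-k}\hat z+o(1)$ for $1\le k\le K$. Equation (5) at level $K+1$, together with (13) and (16), then gives
$$\psi'=-\hat r+o(1),\qquad\hat a_K=\frac{\mu\psi-z_0\hat r}{pn}+\frac ynJ+o(1). \tag{27}$$

We claim that $\overline\psi$ and $J$ are $o(1)$. By (26) and (27), $(\overline\psi)'=\psi-S\psi=o(1)$. Averaging the second relation in (27) gives
$$J=\frac{\mu}{pn}\overline\psi+\frac yn\overline J+o(1).$$
Put $c_1=\mu/(p(n-y))>0$ and $J_1=J-c_1\overline\psi$. Then $J_1=\frac yn\overline{J_1}+o(1)$. Since $y<n$, we conclude that $J=c_1\overline\psi+o(1)$.

Let $Y=u_1+p\sum_{k=2}^{K+1}u_k$, so that $\hat Y=\psi+o(1)$. By (7), (9) and (15),
$$\hat Y'=-\hat r+\varepsilon p\log(1/q)f/\rho+O(\varepsilon^2).$$
Let $U$ be obtained by applying the unit-time average twice to $\hat Y$. Then $U=\overline\psi+o(1)$. We have $\overline f/\rho=O(\varepsilon)$ and $qI=P\hat r-P_1J+o(1)$. Hence (26) gives
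$$U'=\varepsilon\big(S\overline I+o(1)\big)=-\varepsilon\Big(\frac{P_1c_1}qU+o(1)\Big).$$
The relaxation fact gives $U=o(1)$, which proves the claim.

Consequently, up to $o(1)$,
$$I=V\hat r,\qquad\hat h_k=-\sigma^{K-k}z_0\hat r\quad(1\le k\le K),\qquad\hat a_K=\frac{\mu\psi-z_0\hat r}{pn}. \tag{28}$$
Moreover, $\psi$ converges along $\Psi$ to the mean-zero function $\psi_\infty$ with $\partial_x\psi_\infty=-v$. It satisfies $|\psi_\infty(\tau,\cdot)|\le\|v(\tau,\cdot)\|_\infty$. With (15), this proves (11). Since $|\hat h_1|\le1$, we also get $|v|\le1/P\le4$.

### Step 5. Identification of the equation

By (3), (12), (14), (15) and (28), for $1\le k<K$, each of $\hat s_k$ and $\varepsilon\hat a_k$ is a fixed multiple of $\hat r$, up to $o(1)$. These functions and $\hat a_K$ are tame, and $S$ changes them by $o(1)$.

On the event $\Sigma\le\sqrt d$, we have $T_K-(t-1)=O(\sqrt\varepsilon)$ and
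$$d\,\Theta_k=\sum_{j=k}^{K-1}E_j\frac{\langle a_K\rangle_j}{\langle\varepsilon a_j\rangle_j}.$$
By (18), the complementary event contributes $o(1)$ to $\hat b_k$. Thus $b_k^*$ converges, and
$$\hat b_k=\sum_{j=k}^{K-1}\Big(\frac{\hat a_K}{\varepsilon a_j^*}-\frac{\mu\,\varepsilon\hat a_j}{(\varepsilon a_j^*)^2}\Big)+o(1).$$
By Lemma 3, $s^*_{\le j}\to1-h_{j+1}^\infty=(h_j^\infty-h_{j+1}^\infty)/p$ for $j<K$. So, by (12), the coefficient of $\hat a_K$ in $\hat b$ is
$$\sum_{j=1}^{K-1}\frac{s^*_{\le j}}{\varepsilon a_j^*}\longrightarrow\log\frac{h_1^\infty}{h_K^\infty}=\ell .$$
Therefore $\hat b=\ell\hat a_K+\text{const}\cdot\hat r+o(1)$. Combining (21), (22), (28) and (2), we obtain
$$\frac F{qD}=\Gamma\psi-\gamma\hat r+\frac\alpha2\hat r^2-\frac{c_0}{2\pi}\frac f\rho+o(1). \tag{29}$$
Here $c_0=2\pi p\log(1/q)/(qD)$, and $\gamma$ depends only on $K$ and $\mu$.

Let $\Phi\in C_c^\infty((-\infty,0)\times\mathbb T)$, and let $\top$ denote the adjoint for $dt$. Taylor expansion, using the mean and variance of $\zeta$, gives
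$$(1-R)^\top(\Phi\circ\Psi)=-D\varepsilon^2(\Phi_\tau+\Phi_{xx})\circ\Psi,$$
$$-\varepsilon\big(S(1-\kappa)\big)^\top(\Phi\circ\Psi)=\frac{\varepsilon^2}q\,\Phi_x\circ\Psi,$$
up to errors whose $L^1(dt)$ norm is $O(\varepsilon^3\cdot\varepsilon^{-2})=O(\varepsilon)$.

The image of $D\varepsilon^2dt$ under $\Psi$ converges vaguely to $d\tau\,dx$. Testing (22) against $\Phi\circ\Psi$ therefore shows that $v_\tau-v_{xx}$ is minus the $x$-derivative of the limit of (29). Since $\partial_x\psi_\infty=-v$, this is (10). ∎

## 5. An arbitrarily small forcing starts a lasting oscillation

From now on, fix $\chi$ with $2\pi|\gamma|\tau_1\le1$.

**Proposition 5.** *There are $c_*>0$ and $d_0$ with the following property. For $d\ge d_0$ and $0<\rho_0\le\varepsilon^2$, there is $T_1=T_1(d,\rho_0)\ge2$ such that every pseudo-orbit up to a time $T$ satisfies $M(T)<\bar\rho$ and*
$$M(t)\ge c_*\varepsilon,\qquad\sup_{[t-2,t]}|u_1-\lambda|\ge c_*\varepsilon^2\qquad(T_1\le t\le T).$$

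The essential point is that $c_*$ does not depend on $\rho_0$.

*Proof.* We first check that every limit $v$ in Proposition 4 satisfies (1). If the forcing term vanishes, this is Lemma 2. Otherwise $\alpha=0$, because $\alpha\varphi=\lim\rho_0/\bar\rho=0$. Then $v$ is a pure first harmonic, and
$$X(\tau_0+s)=\frac{c_0\varphi}{\sqrt2}\,e^{gs}\,\Big|\int_0^se^{-(g+2\pi\mathrm i\gamma)s'}\chi(s')\,ds'\Big| .$$
By the choice of $\tau_1$, the modulus of the integral is nondecreasing, and it is positive for $s>0$. So (1) holds in this case too.

Define
$$X_d(t)=\frac{\sqrt2}{PL}\Big|\int_{t-L}^t(h_1(t')-h_1^*)\,e^{-2\pi\mathrm it'/L}\,dt'\Big|\le6M(t).$$
In the setting of Proposition 4, $X_d(t)/\rho=X(\tau(t))+o(1)$ for bounded $\tau(t)$. Put $t_*=1/(D\varepsilon^2)$ and $t_1=\tau_1t_*$.

We prove four claims for all large $d$, at times up to $T$. In each case we suppose that the claim fails along a sequence $d\to\infty$ and apply Proposition 4.

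**(a) $M(t)<\bar\rho$.** Otherwise let $t_d$ be the first time at which $M=\bar\rho$. Then $\alpha=1$, $\varphi=0$ and $\Delta(t_d)=\rho$. By (11), $\|v(0,\cdot)\|_\infty\ge1$, contradicting Lemma 2.

**(b) $X_d(t_1)\ge c_2M(t_1)$ for some constant $c_2>0$.** Otherwise, taking $t_d=t_1$, we get a limit with $\tau_0=-\tau_1$ and $X(0)=0$. This forces $\varphi=0$. Then $(\|v\|_2^2)'\le2\Gamma\|v\|_2^2$ gives $v\equiv0$. By (11) and $\varphi=0$, we get $M(t_1)=o(\rho)$, a contradiction.

Choose $0<c_3<\min(c_2,g/9)$ so small that $\|v\|_2\le\sqrt2c_3$, together with the Hölder bound of Proposition 4, implies $\|v\|_\infty\le\frac12$.

**(c) $X_d(t)>c_3M(t)$ for $t\ge t_1$.** Otherwise let $t_d>t_1$ be the first time of equality. Then $X(0)=c_3$. By (1), $X$ increases strictly while it lies in $(0,g/9)$. Hence $X(\tau)<c_3$ for all $\tau<0$, and $|v|\le\frac12$.

By (11), $M$ is then constant and equal to $\rho$ on $[t_d-t_*,t_d]$. If $t_1$ lies in this interval for infinitely many $d$, then (b) contradicts $X\le c_3$. Otherwise the minimality of $t_d$ gives $X(-1)\ge c_3$, again a contradiction.

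**(d) If $t\ge t_1+t_*$ and $M(t)\le g\bar\rho/72$, then $X_d(t)\ge e^{g/3}X_d(t-t_*)$.** In a limit of counterexamples, (c) gives $0<X(0)\le e^{g/3}X(-1)$. But $9\alpha X\le g/2$, so (1) gives $X(0)\ge e^{g/2}X(-1)$. This is a contradiction.

Now $X_d(t_1)\ge c_2\rho_0$. By (d), $X_d$ grows geometrically until $M$ exceeds $g\bar\rho/72$. Since $X_d\le6M$, this happens by a time $T_1(d,\rho_0)$. After that time, (c) gives $X_d\ge c_3g\bar\rho/72$. Finally, $|h_1-h_1^*|\le d\,|u_1-\lambda|$ and $L\le2$, which gives the last bound. ∎

## 6. The finite system tracks a cavity queue

From now on $d$ is fixed. Put $\Lambda=d\nu_d+2$ and $\beta=1/100$.

Give each server an independent unit-intensity Poisson process on $\mathbb R\times[0,\Lambda]$. The two coordinates of a point are its *time* and its *mark*. Each point also carries an independent pair of sizes $(\xi,\xi^0)$, which is an optimal coupling of $G$ and $G_0$.

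In an environment $a$, a point is accepted if its mark is at most $a_{Q(t-)}(t)$. Call $a$ *$m$-admissible* if all its rates are at most $\Lambda$ and $a_k\le\beta$ for $k\ge m$.

For one server and a time interval, let $Z_1$ be twice the number of points with mark at most $\beta$. Let $Z_2$ be the sum of those sizes $\xi$ that exceed $2$. An integer $t$ is a *cut* if

- there are no points in $(t-16m,t]$, and
- $Z_1(t-x,t]\le x/16$ for all $x>0$.

A cut is *clean* if also $Z_2(t-x,t]\le x/16$ for all $x>0$.

The ratios $Z_i(t-x,t]/x$ are reverse martingales in $x$. By the maximal inequality, the condition on $Z_1$ fails with probability at most $32\beta<1$. Conditioning on the absence of points only helps that condition. So cuts have positive probability, and by ergodicity they occur arbitrarily far in the past.

Likewise, the condition on $Z_2$ fails with probability at most $32\Lambda\,\mathcal W_1(G,G_0)$, because $\mathbb E[\xi;\xi>2]\le2\,\mathbb E|\xi-\xi^0|$.

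**Lemma 6.** *Suppose the environment is $m$-admissible on $(t_0,t]$, and the workload at $t_0$ is at most $(t-t_0)/2$. If $t$ is a clean cut, the queue with sizes $\xi$ is empty at $t$. For the queue with sizes $\xi^0$, a cut suffices.*

*Proof.* Suppose the workload at time $t-x$ is at most $x/2$. If $x\le16m$, there are no further arrivals and we are done.

Otherwise, every job present at $t-x/2$ arrived after $t-x$. At most $m$ of these jobs have marks above $\beta$, because the latest such job found fewer than $m$ jobs present. So the workload at $t-x/2$ is at most $2m+x/8\le x/4$. Repeat with $x/2$ in place of $x$. ∎

Thus the cavity queue in an admissible environment $a$ can be started at time $-\infty$: it is empty at every cut. Write $u^a(t)$ for its tails. In a constant environment, this is the unique stationary regime.

**Lemma 7.** *Fix $m$, $B$ and $\eta\in(0,\frac12)$. Let $\delta_N\to0$ and $T_N\to\infty$, and suppose the size laws satisfy $\mathcal W_1(G_N,G_0)\le\delta_N$. There is an integer $T_0$ such that, for all large $N$ and every integer $j\ge0$, the following holds on an event of probability at least $1-e^{-\eta^2N}$.*

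*First, the $N$ servers have at most $2\Lambda(T_0+1)N$ points in $[j-T_0,j+1]$.*

*Second, take any $t\in[j,j+1]$ and any environments $a,\tilde a$. Run the $N$ servers from time $-T_N$ in the environment $\tilde a$, with sizes $\xi$. Suppose that:*

- *at most $\eta N$ initial workloads exceed $T_N/4$;*
- *$a$ is $m$-admissible on $(-\infty,t]$, and $\tilde a$ is $m$-admissible on $(-T_N,t]$;*
- *on $[j-T_0,t]$, each $a_k$ has total variation at most $B(T_0+1)$, and $|a_k-\tilde a_k|\le\delta_N$.*

*Then the empirical tails $u^N$ satisfy $\|u^N(t)-u^a(t)\|_\infty\le5\eta$.*

The event does not depend on the environments. So the lemma applies to environments generated by the system itself.

*Proof.* Choose $T_0$ and then $k_0$ so that, with probability at least $1-\eta/2$, a server has a cut in $[j-T_0,j]$ and fewer than $k_0$ points in $[j-T_0,j+1]$.

Take a time grid of mesh $\theta$, with $1/\theta$ an integer. Let $t^\circ$ be the last grid time not after $t$. For $k<k_0$, define step functions $a_k^\pm$ on $[j-T_0,t^\circ]$ as follows. On each grid cell, round $\inf a_k-\theta$ down and $\sup a_k+\theta$ up to multiples of $\theta$. Then
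$$\int(a_k^+-a_k^-)\le(B+4)(T_0+1)\theta .$$
For large $N$, both $a_k$ and $\tilde a_k$ lie between $a_k^-$ and $a_k^+$. The number of possible triples $\mathfrak b=(t^\circ,a^-,a^+)$ is bounded independently of $N$ and $j$.

Call a server *good for $\mathfrak b$* if it has a clean cut in $[j-T_0,j]$ and its points in $[j-T_0,j+1]$ satisfy the following:

- there are fewer than $k_0$ of them;
- none lies in a band $[a_k^-,a_k^+]$ with $k<k_0$;
- their sizes satisfy $\sum|\xi-\xi^0|\le\theta$;
- their times and $t^\circ$ are pairwise more than $2\theta$ apart modulo one.

For small fixed $\theta$ and large $N$, a server is good with probability at least $1-\eta$, for every $\mathfrak b$.

For a good server, start a queue empty at its last clean cut in $[j-T_0,j]$. Run it with sizes $\xi^0$ and thresholds $a^-$, and let $Q^{\mathfrak b}$ be its length at $t^\circ$. For any other server, put $Q^{\mathfrak b}=0$.

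For a good server, the cavity queue in the environment $a$ has length $Q^{\mathfrak b}$ at time $t$. So does the actual queue, provided its initial workload is at most $T_N/4$. Indeed, all three queues are empty at the cut, by Lemma 6. As long as they have accepted the same points, their departure times differ by at most $\theta$. With sizes $\xi^0$, each departure time is an arrival time plus an integer. So the separation condition makes the three lengths agree just before the next point, and the band condition makes the decisions agree. The separation from $t^\circ$ handles the final time.

Apply Hoeffding's inequality, for every $\mathfrak b$, to the event that a server is good and to the events $\{Q^{\mathfrak b}\ge k\}$, $k\le k_0$. Outside probability $Ce^{-2\eta^2N}$, all these empirical frequencies are within $\eta$ of their means.

In that case, at most $3\eta N$ actual queue lengths differ from $Q^{\mathfrak b}$. The sampling error is at most $\eta$, and the tails of $Q^{\mathfrak b}$ are within $\eta$ of $u^a(t)$. The total error is at most $5\eta$. A Poisson tail bound gives the bound on the number of points. ∎

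## 7. Proof of Theorem 1

By Lemma 3, we may increase $d_0$ so that, for $d\ge d_0$,
$$\Delta\le\bar\rho\ \Longrightarrow\ u_{K+1}\le1-\tfrac34n,\qquad\text{and}\qquad d\nu_d(1-\tfrac12n)^{d-1}\le\tfrac12\beta. \tag{30}$$
Fix $d\ge d_0$. For small $\delta$ the load is close to $\lambda<1$.

Suppose the theorem fails for this $d$. Then there are stationary systems with $N\to\infty$, $\nu_N\to\nu_d$ and $\mathcal W_1(G_N,G_0)\to0$ for which the supremum of the covariances tends to zero. By exchangeability, $\operatorname{Var}u_k^N\to0$ for each $k$. Along a subsequence, $u_k^N\to u_k^*$ in probability for every $k$, with $u^*$ deterministic.

Realize these systems with the Poisson points of Section 6. Let $\tilde a_k(t)$ be the arrival rate at a given queue of length $k$. For unoccupied levels, set $\tilde a_k(t)=A_k(u^N(t-))$. Under either sampling rule,
$$\tilde a_k(t)=A_k(u^N(t-))+o(1),$$
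uniformly in $k$ and in the state. Also, $\|A(u)-A(u')\|_\infty\le d^2\nu_d\|u-u'\|_\infty$.

### Step 1. $u_k^*\to0$ as $k\to\infty$

Fix $k\ge2$ and one server. By level crossing, services that start with at least $k$ jobs present occur at the same rate as arrivals that find at least $k$ jobs. That rate tends to $\nu_d(u_k^*)^d$. The size of a job entering service is independent of the past of the queue lengths. So the probability that such a service is in progress tends to $\lambda(u_k^*)^d$.

The probability that a job of size above $2$ is in service is $\nu_N\mathbb E[\xi;\xi>2]$, which tends to zero. Hence, for every $j$,
$$u^*_{k+j}\le\lambda(u_k^*)^d+\mathbb P(\mathrm{Poisson}(2\Lambda)>j).$$
Letting $j\to\infty$ and then $k\to\infty$ gives $u_\infty^*\le\lambda(u_\infty^*)^d$, where $u_\infty^*=\lim_ku_k^*$. So $u_\infty^*=0$.

Given the queue lengths, the sizes of the waiting jobs are i.i.d. with law $G_N$. It follows that the stationary workloads of one server are tight.

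### Step 2. $u^*$ is an equilibrium

By Step 1 and monotonicity in $k$, $\|u^N(t)-u^*\|_\infty\to0$ in probability at each fixed time. On any interval, $u_k^N$ increases by at most the number of Poisson points divided by $N$. Comparing with both endpoints of the cells of a fine time grid shows that the convergence is uniform on bounded intervals.

We can therefore choose $T_N\to\infty$ slowly and $\delta_N\to0$ so that, with probability tending to one:

- at most $\delta_NN$ workloads at time $-T_N$ exceed $T_N/4$;
- $\|u^N-u^*\|_\infty\le\delta_N$ and $\|\tilde a-A(u^*)\|_\infty\le\delta_N$ throughout $(-T_N,0]$.

We also take $\delta_N$ large enough to bound $\mathcal W_1(G_N,G_0)$ and the rate error above.

Choose $m$ with $A_k(u^*)\le\beta/2$ for $k\ge m$. Apply Lemma 7 with $a\equiv A(u^*)$, $t=0$ and arbitrarily small $\eta$. This gives $u^a=u^*$, so $u^*$ is an equilibrium.

### Step 3. The forced system oscillates for an exponentially long time

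The order of the following choices matters.

1. Choose $\eta>0$ with $5\eta\le\min\{n/8,\ c_*\varepsilon^2/3,\ c_*\varepsilon^3/(d^2\nu_d)\}$.
2. Choose $\rho_0\le\varepsilon^2$ so small that $\int f^2\le\eta^2/8$. Let $T_1=T_1(d,\rho_0)$.
3. Choose $0<\eta_1\le\eta$ with $5\eta_1d^2\nu_d\le\varepsilon^2\rho_0$.

Let $\mathbb P^f$ be the law of the system that is stationary up to time $0$, after which the arrival rate at each idle server is changed by $f(t)$. From its trajectory, define
$$a_k(t)=\begin{cases}A_k(u^*),&t\le0,\\ A_k(u^N(t-))+\mathbf 1_{\{k=0\}}f(t),&t>0,\end{cases}$$
and let $u=u^a$. Let $t^\dagger$ be the first positive time at which $u_{K+1}^N>1-n/2$. By (30), with probability tending to one, both $a$ and the actual rates are $(K+1)$-admissible up to time $t^\dagger$.

On a window where the bound of Lemma 7 on the number of points holds, each $u_k^N$ has total variation at most $5\Lambda(T_0+1)$. So the variation hypothesis of that lemma holds with a constant $B$ depending only on $d$.

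Put $\mathcal T_N=e^{\eta^2N/2}$. Apply Lemma 7 with $\eta$ for all $j\le\mathcal T_N$, and with $\eta_1$ for the finitely many $j\le T_1$. By a union bound, with probability tending to one, for all $0\le t\le t^\dagger\wedge\mathcal T_N$,
$$\|u^N(t)-u(t)\|_\infty\le\begin{cases}5\eta_1,&t\le T_1,\\5\eta,&t>T_1.\end{cases} \tag{31}$$
Since $u$ is continuous, the same bounds hold for $u^N(t-)$ when $t>0$.

Work on this event. By the choice of $\eta_1$, condition (9) holds up to time $T_1\wedge t^\dagger$. If $t^\dagger\ge T_1$, Proposition 5 gives $M(T_1)\ge c_*\varepsilon$. By the choice of $\eta$, (9) then continues to hold. In either case, $u$ is a pseudo-orbit up to time $t^\dagger\wedge\mathcal T_N$.

Proposition 5, (30) and (31) give $u^N_{K+1}\le1-\frac58n$ at that time. Hence $t^\dagger>\mathcal T_N$. Proposition 5 and (31) also give
$$\sup_{[t-2,t]}|u_1^N-\lambda|\ge\tfrac23c_*\varepsilon^2\qquad(T_1\le t\le\mathcal T_N).$$

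Define
$$\mathcal C_t=\Big\{\sup_{[t-2,t]}|u_1^N-\lambda|<\tfrac12c_*\varepsilon^2\Big\},\qquad j_N=\lfloor\mathcal T_N/T_1\rfloor,\qquad\mathcal E=\mathcal C_0\cap\bigcap_{j=1}^{j_N}\mathcal C_{jT_1}^{\,c}.$$
By Step 2 and $u_1^*=\lambda$, the event $\mathcal C_0$ has probability tending to one. Therefore $\mathbb P^f(\mathcal E)\to1$.

### Step 4. Removing the forcing

Let $\mathbb P$ be the law of the unforced stationary system. Under $\mathbb P$, an idle server receives jobs at a rate $\tilde a_0\ge\nu_N\ge1$. Hence
$$(\tilde a_0+f)\log(1+f/\tilde a_0)-f\le f^2.$$
The likelihood-ratio formula for point processes bounds the relative entropy:
$$\mathrm{KL}(\mathbb P^f\,\|\,\mathbb P)\le N\int f^2\le N\eta^2/8 .$$
The entropy inequality $\mathbb P^f(\mathcal E)\log(1/\mathbb P(\mathcal E))\le\mathrm{KL}(\mathbb P^f\|\mathbb P)+\log2$ now gives, for large $N$,
$$\mathbb P(\mathcal E)\ge\tfrac14e^{-N\eta^2/4}.$$

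On the other hand, the shifts of $\mathcal E$ by $0,T_1,\dots,j_NT_1$ are pairwise disjoint. By stationarity they have equal probability under $\mathbb P$. So
$$\mathbb P(\mathcal E)\le\frac1{j_N+1}\le T_1e^{-N\eta^2/2}.$$
These two bounds are incompatible for large $N$. This proves Theorem 1. ∎

## References

- **[AgR]** R. Aghajani, K. Ramanan. The hydrodynamic limit of a randomized load balancing network. *Ann. Appl. Probab.* 29 (2019).
- **[AR]** P. Agarwal, K. Ramanan. Invariant states of hydrodynamic limits of randomized load balancing networks. arXiv:2008.08510.
- **[B]** M. Bramson. Stability of join the shortest queue networks. *Ann. Appl. Probab.* 21 (2011), 1568–1625.
- **[BLP1]** M. Bramson, Y. Lu, B. Prabhakar. Randomized load balancing with general service time distributions. *Proc. ACM SIGMETRICS* (2010), 275–286.
- **[BLP2]** M. Bramson, Y. Lu, B. Prabhakar. Asymptotic independence of queues under randomized load balancing. *Queueing Syst.* 71 (2012), 247–292.
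- **[BLP3]** M. Bramson, Y. Lu, B. Prabhakar. Decay of tails at equilibrium for FIFO join the shortest queue networks. *Ann. Appl. Probab.* 23 (2013), 1841–1878.
- **[FC]** S. Foss, N. Chernova. On the stability of a partially accessible multi-station queue with state-dependent routing. *Queueing Syst.* 29 (1998).
- **[FW]** M. Freidlin, A. Wentzell. *Random Perturbations of Dynamical Systems.* Springer.
- **[Go]** J. Goodman. Stability of the Kuramoto–Sivashinsky and related systems. *Comm. Pure Appl. Math.* 47 (1994).
- **[Gr]** C. Graham. Chaoticity on path space for a queueing network with selection of the shortest queue among several. *J. Appl. Probab.* 37 (2000).
- **[Ka]** E. Yu. Kalimulina. Critical heavy traffic and diffusion limits for shortest-of-$d$ dynamic routing. arXiv:2611.22569 (2026).
- **[LL]** Q.-L. Li, J. C. S. Lui. Block-structured supermarket models. arXiv:1406.0285.
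- **[LM]** M. Luczak, C. McDiarmid. Asymptotic distributions and chaos for the supermarket model. *Electron. J. Probab.* 12 (2007), 75–99.
- **[M]** M. Mitzenmacher. The power of two choices in randomized load balancing. *IEEE Trans. Parallel Distrib. Syst.* 12 (2001), 1094–1104.
- **[RSV]** A. Rybko, S. Shlosman, A. Vladimirov. Spontaneous resonances and the coherent states of the queuing networks. arXiv:0708.3073.
- **[VDK]** N. Vvedenskaya, R. Dobrushin, F. Karpelevich. Queueing system with selection of the shortest of two queues: an asymptotic approach. *Probl. Inf. Transm.* 32 (1996).
- **[VH]** B. Van Houdt. Global attraction of ODE-based mean field models with hyperexponential job sizes. arXiv:1811.05239.
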